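\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Geo}{\mathfrak{Geo}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Geometric Knot Spaces Are Universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The embedded $n$-sided polygons in three-space, with edge lengths free to
vary, form an open subset of $\R^{3n}$. We show that its components realize
every finite homotopy type, within every topological knot type. Given a knot
$K$ and a finite connected complex $X$, for all large $n$ there is a
component which consists of polygons of type $K$ and is homotopy equivalent
to $SO(3)\times X$. In particular, there are topological unknots which are
geometrically knotted, and a component of unknots can have fundamental group
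$\Z_2\times G$ for any finitely presented group $G$.
\end{abstract}

\maketitle

\section{Introduction}

Imagine a closed loop of $n$ thin rods joined by hinges. The rods may
telescope to any length, but they may neither bend nor pass through one
another. Its positions are the embedded polygons with $n$ labelled vertices,
and these form an open set $\Geo^{(n)}\subset\R^{3n}$, studied first by
Randell \cite{Randell}. A path in this space is a \emph{geometric isotopy},
and a path-component is a \emph{geometric knot type}.

For a loop of string the corresponding spaces are tightly constrained. By
Hatcher's proof of the Smale conjecture, the smooth parametrized unknots in
$\R^3$ form a space with the homotopy type of $SO(3)$ \cite{Smale,BH}. The
homotopy type of the component of any other knot is governed by the geometric
decomposition of its complement \cite{Budney}.

Much less is known about rods. Calvo \cite{Calvo,Hex} proved that
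$\Geo^{(6)}$ and $\Geo^{(7)}$ have five components each, and that a component
of hexagonal trefoils has fundamental group $\Z_2$. In both spaces the
unknots form a single component. He recorded as an open question whether, for
some $n$, an unknotted polygon can be impossible to flatten. Such polygons do
exist when the edge lengths are prescribed \cite{CJ,Biedl,Toussaint}, but
those examples rely on certain edges being unable to change length. Recently
Kolpakov and Rivin \cite{KR} showed that $\Geo^{(n)}$ has $n^{\Theta(n)}$
components. Their lower bound counts topological knot types, so it does not
separate polygons of the same type.

The following theorem shows that the topology of a geometric knot type can be
arbitrary, whatever the underlying knot may be.

\begin{Thm}\label{main}
Let $K$ be a tame knot type and $X$ a finite connected simplicial complex.
For every sufficiently large $n$, the space $\Geo^{(n)}$ has a
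path-component $\mathcal C$ such that
\begin{enumerate}
\item every polygon in $\mathcal C$ has topological type $K$,
\item $\mathcal C$ is homotopy equivalent to $SO(3)\times X$, and
\item no polygon in $\mathcal C$ is planar.
\end{enumerate}
\end{Thm}

The factor $SO(3)$ accounts for rotations. Taking $X$ to be a wedge of
circles, or a presentation complex, gives the following consequences.

\begin{Cor}
There are topological unknots which are geometrically knotted. For every $K$,
the number of components of type $K$ in $\Geo^{(n)}$ tends to infinity with
$n$. For every finitely presented group $G$ and all large $n$, one of these
components has fundamental group $\Z_2\times G$.
\end{Cor}

Theorem~\ref{main} is an analogue of the universality theorems of Mn\"ev
\cite{Mnev} for point configurations, of Kapovich and Millson \cite{KM} for
planar linkages, and of Abel et al.\ \cite{Abel} for noncrossing planar
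linkages. We borrow from them the idea of encoding a space by a mechanism.
There, however, incidences, orientations or lengths may be imposed at will.
Here the only rule is that edges do not meet, so the polygon must hold itself
in place, and it must do so even if it is unknotted.

In Section~\ref{mech} we build a polygon $Q$ whose small motions, when
limited by certain stationary rails, model $X$. In Section~\ref{cage} we
thread the rails into a long path which is nearly rigid up to projective
transformations. This path is badly knotted, so in Section~\ref{ribbon} we
double it into a ribbon running from $Q$ to a triangle. Topologically the
ribbon can be withdrawn, by slipping the triangle over the rails that hold
it, rather like the loops of the unknot of Freedman, He and Wang \cite{FHW}.
Geometrically it cannot. Section~\ref{assemble} identifies the resulting
component.

\section{A Mechanism with Prescribed Homotopy Type}\label{mech}

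Let $B_r$ be the open ball of radius $r$ about the origin. Our construction
takes place in $B_{32}$. For segments $e=ab$ and $f=cd$, write
$\vec e=b-a$ and $\vec f=d-c$, and put
\[ F(e,f)=(\vec e\times\vec f\,)\cdot(c-a). \]
This determinant vanishes exactly when $e$ and $f$ are coplanar. A
\emph{displacement} $u$ assigns a vector to each vertex, and $|u|$ is the
largest of their lengths. Interpolating along an edge $e$ gives vectors
$u_e(x)$ for $x\in e$. Their components perpendicular to $e$ make up the
\emph{normal displacement} of $e$. For any $x\in e$ and $y\in f$, the value
of $F$ after the displacement is
\begin{equation}\label{lin}
(\vec e\times\vec f\,)\cdot\bigl(y-x+u_f(y)-u_e(x)\bigr)
+O\bigl(|u|^2+|u|\,|y-x|\bigr).
\end{equation}

\begin{Lem}\label{contact}
Suppose that $e$ and $f$ are at distance at most $2\rho$, and that each
endpoint of either is more than $6\rho$ from the other segment. After a
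displacement with $|u|\le\rho$, they meet if and only if $F=0$.
\end{Lem}

\begin{proof}
The displaced segments are at distance at most $4\rho$, and this distance is
not attained at an endpoint. But the distance between disjoint coplanar
segments is always attained at an endpoint.
\end{proof}

We may assume that $X$ has vertices $1,\dots,l$ with $l\ge2$. After
barycentric subdivision, we may also assume that any pairwise adjacent
vertices span a simplex. A \emph{selector} $\omega$ picks one member from
each non-adjacent pair of vertices. The vertices that it never picks span a
simplex $S(\omega)$, possibly empty. Every maximal simplex arises in this
way, so the $S(\omega)$ cover $X$.

Let $\Omega$ be the open unit ball centered at $(30,0,0)$. A \emph{gauge} on
a segment $e$ is a functional $\nu\cdot u_e(x)$, where $x$ is interior to
$e$, the unit vector $\nu$ is perpendicular to $e$, and the plane
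$x+\nu^\perp$ meets $B_1$. The admissible $\nu$ form a nonempty open set, so
four suitable gauges determine the normal displacement of $e$.

Our mechanism is a collection of \emph{parts} in $\Omega$, each a segment or
a two-edge path. Its displacements are subject to three kinds of linear
conditions.
\begin{enumerate}
\item A \emph{gauge condition} is an inequality $\nu\cdot u_e(x)<\lambda$.
For the moment we also allow equations $\nu\cdot u_e(x)=0$.
\item Where two segments cross at an interior point $x$, a \emph{crossing
condition} reads $\nu\cdot(u_f(x)-u_e(x))>0$. We may choose either common
unit normal $\nu$.
\item A \emph{corner} is a two-edge path whose middle vertex is interior to
a segment $g$, the three directions being independent. Projected along $g$,
the two edges span a sector. The \emph{corner condition} requires the
displacement of $g$ relative to that vertex to project outside the closed
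sector. It is a disjunction of two inequalities of the form (ii), one for
each edge of the corner.
\end{enumerate}

A \emph{rocker} is a segment on which two independent gauges at one point,
the pivot, are required to vanish. Its normal displacement has two degrees of
freedom. A \emph{lever} is a rocker on which a third gauge, at another point,
must vanish. Its normal displacement is described by one linear coordinate.

Suppose that two skew levers have coordinates $x$ and $x'$, and lay a generic
rocker across both. The normals at the two crossings are independent, and
neither lever moves within the plane of its crossing. Hence the rocker has
linear coordinates $(s,t)$ in which the first crossing condition is our
choice of $s<x$ or $s>x$, and the second is our choice of $t<x'$ or $t>x'$.

Start with pairwise skew levers having coordinates $x_1,\dots,x_l$. For each
non-adjacent pair $\{i,j\}$, lay a rocker across levers $i$ and $j$, with
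$s>x_i$ and $t>x_j$. Place a corner on this rocker whose sector is
$\{s\ge0,\ t\ge0\}$, and hold its two edges still by gauge equations. The
corner condition is then
\[ s<0\quad\text{or}\quad t<0 . \]
We associate the first alternative with $i$ and the second with $j$.

Next put $y_1=x_1$. For $i=2,\dots,l$, lay a rocker across the levers with
coordinates $y_{i-1}$ and $x_i$, with $s<y_{i-1}$ and $t<x_i$. Lay a new
lever across this rocker, in a plane whose normal measures a combination
$as+bt$ with $a,b>0$. Scale its coordinate $y_i$ so that the crossing
condition is $y_i<as+bt$. Finally impose the gauge condition $y_l>1$. These
conditions can be met exactly when $\sum c_ix_i>1$, for certain constants
$c_i>0$. All the choices can be made generically, so that the parts meet only
at the specified points, and these points are distinct.

For a nonempty family $W$ of selectors, let $\mathcal L(W)$ be the system
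consisting of all gauge and crossing conditions, together with every corner
alternative picked by some member of $W$. If a vertex $i$ is never picked, we
solve $\mathcal L(W)$ by taking $x_j=-1$ for $j\ne i$ and $x_i$ large. If
every vertex is picked, even the weak form of the system is inconsistent,
since it forces every $x_i\le0$.

Now replace each gauge equation by the pair of inequalities
$\pm\nu\cdot u_e(x)<\varepsilon$. By Farkas' lemma, the inconsistent weak
systems stay inconsistent for small $\varepsilon$. Fix one solution of each
consistent system. On each edge, bound four independent gauges from both
sides by a constant so large that these solutions survive. The normal
displacements are now bounded, and compactness gives the following.

\begin{Lem}\label{model}
The system $\mathcal L(W)$ has a solution if
$\bigcap_{\omega\in W}S(\omega)\neq\emptyset$. Otherwise it has none, even
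after all its inequalities are relaxed by a sufficiently small amount. Both
statements persist under small perturbations of the gauges.
\end{Lem}

We join the parts by polygonal arcs in $\Omega$ to form a closed polygon $Q$.
It should have no further self-intersections, and no consecutive edges should
be collinear. Our solutions are extended by zero on the new vertices. We can
arrange that, for one solution $u^\circ$ and all small $\sigma>0$, the
polygon $Q+\sigma u^\circ$ has type $K$. Indeed, the displaced parts are
disjoint arcs. Together with short segments joining them at the crossings and
corners, they form a graph which has the same regular neighborhood as the
undisplaced parts. Disjoint arcs in a ball can be completed to a knot of any
type. The completing arcs can be chosen to miss the short segments, and can
then be pushed out of this neighborhood except at their ends.

Mark a new vertex $o$ of $Q$ whose two neighbors are also new. Let $T$ be a
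triangle in $-\Omega$ with a marked vertex $o'$. On each new edge of $Q$ and
each edge of $T$, bound four independent gauges from both sides, again so
generously that our solutions survive.

Each gauge condition $\nu\cdot u_e(x)<\lambda$ will be enforced by a
\emph{rail}. This is a segment in the plane $x+\nu^\perp$ which starts in
$B_1$, crosses $e$ at $x$, and ends just beyond. After perturbing the gauges,
the rails are pairwise disjoint and each meets $Q\cup T$ only at its own
point $x$. From the far end of each rail, return by a second edge to a point
of $B_1$ obtained by moving the starting point slightly in the direction
$\nu$. We call this two-edge path a \emph{needle}. We take the triangles
spanned by the needles so thin that they are pairwise disjoint and meet
$Q\cup T$ only at the points $x$.

\section{A Rigid Cage}\label{cage}

Fix a small $\eta>0$, to be specified later. For a large integer $N$ put
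\begin{gather*}
\delta=N^{-.99},\qquad \sigma=N^{-.98},\qquad \rho=N^{-.97},\\
\gamma=N^{-.87},\qquad \alpha=N^{-.7},\qquad \mu=N^{-1.92}.
\end{gather*}
The relations that matter most are
\[ \delta\log N\ll\sigma\ll\rho\qquad\text{and}\qquad\rho^2\log N\ll\mu. \]
Implied constants may depend on $\eta$ and on the objects of
Section~\ref{mech}, but not on $N$. Translate the needle for the condition
$\nu\cdot u_e(x)<\lambda$ by $\sigma\lambda\nu$.

We shall construct a path $v_1v_2\cdots v_m$ from $v_1=o$ to $v_m=o'$, called
the \emph{core}, which contains all the needles. The neighbors of $o$ in $Q$
will be called $v_0$ and $w_0$, and those of $o'$ in $T$ will be called
$v_{m+1}$ and $w_{m+1}$. We also use two fixed auxiliary points $v_{-1}$ and
$v_{m+2}$, which are not vertices. Write
\[ \pi_i(x)=\det(v_i-v_{i-1},\,v_{i+1}-v_{i-1},\,x-v_{i-1}),\qquad
\tau_i=\pi_i(v_{i+2})=-\pi_{i+1}(v_{i-1}). \]
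The \emph{torsion} $\tau_i$ is the determinant of three consecutive edge
vectors. We want $\tau_i>0$ for $0\le i\le m$, and also
\begin{equation}\label{ends}
\begin{aligned}
\pi_0(w_0)&>0,& \pi_1(w_0)&<0,& \pi_2(w_0)&<0,\\
\pi_{m+1}(w_{m+1})&>0,& \pi_m(w_{m+1})&<0,& \pi_{m-1}(w_{m+1})&>0.
\end{aligned}
\end{equation}

Choose $v_2\in B_1$ generically, and name the neighbors of $o$ so that
$\pi_1(w_0)<0$. Then choose $v_3\in B_1$ so that $\pi_2$ is negative at $v_0$
and $w_0$, and choose $v_{-1}$ so that $\pi_0$ is positive at $v_2$ and
$w_0$. Each of the last two choices imposes two independent linear
inequalities, so it is possible. In the same way we choose
$v_{m-1},v_{m-2}\in B_1$ and $v_{m+2}$ to obtain the second line of
\eqref{ends} and $\tau_{m-1},\tau_m>0$.

A \emph{rod} is a segment of length $20$ with midpoint in $\overline{B_5}$.
The following pieces of the core are called \emph{special}:
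\begin{enumerate}
\item the paths $v_1v_2v_3$ and $v_{m-2}v_{m-1}v_m$, and the needles;
\item a path in $B_1$ with positive torsions and five vertices, no four of
them coplanar, which we call the \emph{frame};
\item finitely many \emph{base rods}, with midpoints in $B_3$, which
approximate every rod with midpoint in $B_3$ to within $\eta$.
\end{enumerate}
We put these pieces in general position. Thus they are disjoint, the base
rods are pairwise skew, and no special vertex lies on the line of a special
edge not containing it. Outside $B_{20}$, the triangle of a needle meets no
other piece, and the two end paths meet $Q\cup T$ only at $o$ and $o'$.

\begin{Lem}\label{thread}
There are $c_0>0$ and $k$, independent of $\eta$ and $N$, with the following
property. The special pieces and any further rods can be threaded into one
path from $o$ to $o'$ by inserting, in each gap, any prescribed number
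between $k$ and $2k$ of new vertices. These lie in $B_1$, and all torsions
exceed $c_0$. This remains so when vertices are moved by at most $c_0$.
\end{Lem}

\begin{proof}
Attach a vertex in $B_1$ to each end of each rod, so as to make its torsion
positive. All the ends to be joined are now in $B_1$. Such an end can always
be prolonged within $B_1$ with positive torsion.

Given independent pairs of vectors $(a,b)$ and $(a',b')$, there are
arbitrarily short $d_1,d_2,d_3$ such that every three consecutive terms of
$a,b,d_1,d_2,d_3,a',b'$ have positive determinant. To see this, choose $d_1$
and $d_3$ generically subject to the first and last conditions. The other
three conditions are then independent linear inequalities on $d_2$.

To join two distinct ends with difference vector $D$, choose a short $d$
independent of $D$. Apply the last paragraph before and after the pair
$(D,d)$, and subtract all the short vectors from $D$. The constants are
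uniform because the space of rods is compact.
\end{proof}

In particular, edge lengths and the sines of angles between consecutive edges
will be bounded below, independently of $\eta$ and $N$.

We now choose $N$ independent random rods, called \emph{guards}. For each
one, choose uniformly a base rod $L$, a point $y\in L$ within distance $1$ of
its midpoint, and a direction making an angle at least $\eta/2$ with $L$. The
guard has this direction. Its midpoint is obtained by moving $y$ a distance
$2\delta$ along the common normal, to a randomly chosen side.

\begin{Lem}\label{random}
With probability tending to $1$, the guards have these properties.
\begin{enumerate}
\item Let $L$ be a base rod with midpoint $y$, let $\ell$ be any line, and
let $x\in\ell$ satisfy $\eta\le|x-y|\le8$. Suppose that $xy$ makes angles at
least $\eta$ with $\ell$ and $L$. For each of the four choices of sides, some
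guard passes $\ell$ and $L$ on those sides, at distances between $1.5\delta$
and $2.5\delta$, with the points of closest approach within $\eta^2$ of $x$
and $y$.
\item For every $s\ge\delta$, the line of each guard passes within $s$ of the
lines of at most $Ns\log^2N$ other guards.
\item If the line of one guard passes within $2\gamma$ of another guard, they
make an angle at least $\alpha$. Every guard makes an angle at least $\alpha$
with each special edge, and its line is at distance at least $\alpha$ from
each special vertex.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Fix the data and a point $y'\in L$ near $y$. The directions from $y'$ to
points of $\ell$ near $x$ form an arc of a great circle. Across this arc, the
signed distance from the guard to $\ell$ changes at a rate bounded above and
below. So a guard qualifies, with room to spare, with probability at least a
constant times $\delta$. Since $N\delta=N^{.01}$, a union bound over a
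$\delta^2$-net of data finishes the proof.

(ii) Fix one guard $f$. Its line stays a definite distance from coinciding
with any base rod, since it is transverse to its own base rod and the others
are skew to that one. Thus the point $y$ of a second guard is within $r$ of
this line with probability $O(r)$. Given that $y$ is at distance $r$, the two
lines pass within $s$ of each other with probability $O(s/r)$. The total
probability is $O(s\log N)$. Apply Chernoff's bound for each $f$ and dyadic
values of $s$.

(iii) A bad pair of guards requires an angle less than $\alpha$, and a point
$y$ within $O(\alpha)$ of the other line. This has probability
$O(\alpha^3)$, and $N^2\alpha^3\to0$. The remaining events have probability
$O(\alpha^2)$ for each guard, and $N\alpha^2\to0$.
\end{proof}

Fix such guards and thread them by Lemma~\ref{thread}. Call the inserted
vertices \emph{free}. We next move vertices slightly so that the core
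satisfies two conditions:
\begin{enumerate}
\item[(V)] no vertex is within $\gamma$ of the line of an edge not containing
it;
\item[(M)] $|F(e,f)|\ge\mu$ whenever $e$ and $f$ have no common vertex and
are at distance at most $2\rho$.
\end{enumerate}
Special vertices stay fixed. Each free vertex is chosen uniformly in a ball
of small fixed radius. Each end of a guard is chosen uniformly in a solid
cylinder of radius $\delta/10$, whose axis is a terminal piece of the guard
of small fixed length. These choices are independent. The conclusion of
Lemma~\ref{random}(i) survives, with distances between $\delta$ and $3\delta$
and with $2\eta^2$ in place of $\eta^2$.

We use the following form of the Lov\'asz local lemma \cite{EL,MR}. Suppose
that each bad event depends on at most four of the independent variables, and
that for each variable the events depending on it have total probability at
most $1/100$. Then all the bad events can be avoided.

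First consider the failure of (V) for a vertex $x$ and an edge $g$.
\begin{enumerate}
\item If $x$ is free, the probability is $O(\gamma^2)$.
\item Suppose that $g=vp$ with $p$ free. Given $x$ and $v$, the probability
is $O(\min(1,\gamma^2/|x-v|^2))$. This averages to $O(\gamma^2)$ if $v$ is
free, if both points are special, or if they are the ends of one guard.
Otherwise one of them is the end of a guard whose line is at some distance
$d$ from the other, and it averages to $O(\gamma^2/\max(\gamma,d))$. By
Lemma~\ref{random}(ii) and (iii), the total for any variable is
$O(N\gamma^2/\alpha+N\alpha\gamma\log^2N)$.
\item In the remaining cases, $g$ is a guard or is special. If $x$ is
special, failure is impossible. If $x$ is the end of a guard, failure
requires the line of $g$ to pass within $2\gamma$ of that guard, and then has
probability $O(\gamma/\alpha)$. The total for any variable is
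$O(N\gamma^2\alpha^{-1}\log^2N)$.
\end{enumerate}

Next consider the event that (M) fails for $e$ and $f$ although (V) holds for
their endpoints. As a function of any one endpoint, $F$ is affine, with
gradient at least a constant times $\gamma$. If some endpoint is free, the
probability is therefore $O(\mu/\gamma)$, for a total of $O(N\mu/\gamma)$. If
both edges are special, the event is impossible. Otherwise one edge is a
guard and the probability is $O(\mu/(\gamma\delta))$. Each variable occurs in
$O(N\rho\log^2N)$ possible events of this last kind.

All these totals are $O(N^{-.02})$. We may therefore fix a core which
satisfies (V) and (M).

Now double it. Introduce vertices $w_1,\dots,w_m$, initially at $w_i=v_i$,
and consider the closed polygon
\[ v_0,\,v_1,\dots,v_m,\,v_{m+1},\,w_{m+1},\,w_m,\dots,w_1,\,w_0,\,\dots, \]
completed by the rest of $Q$. Call this singular polygon $P_0$. Put
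$e_i=v_iv_{i+1}$ and $e_i'=w_iw_{i+1}$. For $1\le i<m$ these are the
\emph{ribbon edges}. Two ribbon edges are \emph{in contact} if in $P_0$ they
lie over core edges which have no common vertex and are at distance at most
$2\rho$. Let $\mathcal B$ be the set of polygons $P_0+u$ with $|u|\le\rho$
and with $u=0$ at the five vertices $v_i$ of the frame.

\begin{Thm}\label{rigid}
There are arbitrarily small $\eta$ for which the following holds for all
large $N$. If $P\in\mathcal B$, and no pair of ribbon edges in contact has
determinants of opposite signs in $P$ and $P_0$, then the normal displacement
of every ribbon edge is at most $\delta\log N$.
\end{Thm}

\begin{proof}
Suppose that two ribbon edges $e,f$ have interior points of closest approach
$x,y$, at distance between $\delta$ and $3\delta$, and make an angle at least
$\eta/2$. If $\nu$ is the unit vector from $x$ to $y$, then \eqref{lin}
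gives, for large $N$,
\begin{equation}\label{push}
\nu\cdot\bigl(u_f(y)-u_e(x)\bigr)\ge-4\delta .
\end{equation}

If the theorem is false, there is a sequence of counterexamples with
$\eta\to0$ and with $N$ growing as fast as we please. In each, divide the
normal displacements of the ribbon edges by their maximum, which exceeds
$\delta\log N$. This gives a finite set of pairs, each consisting of a
segment and an affine normal field on it of size at most $1$. These pairs lie
in a fixed compact space. Pass to a subsequence along which the sets have a
Hausdorff limit $\mathcal S$. Some member of $\mathcal S$ has a nonzero
field. We shall show that all the fields vanish.

Let $(s,a)\in\mathcal S$, and let $x$ be interior to $s$. Let $L$ be any rod
with midpoint $y\in B_3$. Along a further subsequence, base rods with their
fields converge to some $(L,b)\in\mathcal S$. Suppose that $0<|x-y|<8$ and
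that $xy$ is parallel to neither $s$ nor $L$. Let $\nu$ be either unit normal
to $s$ and $xy$, and $\nu'$ either unit normal to $L$ and $xy$. By
Lemma~\ref{random}(i) and \eqref{push}, there is a limit of guards
$(g,a_g)\in\mathcal S$, passing through $x$ and $y$, such that
\begin{equation}\label{guard}
\nu\cdot a(x)\le\nu\cdot a_g(x),\qquad \nu'\cdot a_g(y)\le\nu'\cdot b(y).
\end{equation}

Suppose now that $(s,a)$ and $(s',a')$ both have $x\in B_2$ as an interior
point, and that $\nu$ is perpendicular to both. Choose $L$ in the plane
$x+\nu^\perp$, with $y$ near $x$ and in general position. A field $a_g$ has
Lipschitz constant less than $1$, because guards are long. Using
\eqref{guard} with $\nu'=\nu$, and again with both signs reversed, we get
\[ |\nu\cdot a(x)-\nu\cdot b(y)|\le|x-y|. \]
The same holds for $a'$ with the same $b$. Letting $y\to x$ shows that
$\nu\cdot a(x)=\nu\cdot a'(x)$.

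This common value thus depends only on $x$ and $\nu$. Extended homogeneously
in $\nu$, it is linear on every plane through the origin, and hence linear.
So it equals $\nu\cdot\xi(x)$ for a vector field $\xi$ on $B_2$. This field
is continuous because $\mathcal S$ is compact. Along any line, its normal
component is affine.

It is classical that such a field is an infinitesimal projective
transformation,
\begin{equation}\label{proj}
\xi(x)=\xi_0+Ax+(\phi\cdot x)\,x .
\end{equation}
To recall the proof, we may mollify and assume that $\xi$ is smooth. Since
$D^2\xi(v,v)$ is parallel to $v$ for all $v$, we have
$\partial_i\partial_j\xi^r=\phi_i\delta_j^r+\phi_j\delta_i^r$ for some
functions $\phi_i$, where $\delta^r_j$ is the Kronecker symbol. Symmetry of
third derivatives makes the $\phi_i$ constant. We use \eqref{proj} to extend
$\xi$ to $\R^3$.

A member of $\mathcal S$ whose segment meets $B_2$ carries the normal
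component of $\xi$, since two affine fields that agree on an interval agree
everywhere. Any other $(s,a)\in\mathcal S$ still has an interval in $B_6$.
For $x$ in this interval and $y\in B_1$ off the line of $s$, the first
inequality of \eqref{guard}, used with both signs, gives
$\nu\cdot a(x)=\nu\cdot\xi(x)$. Varying $y$ and $x$ shows that $a$ too is the
normal component of $\xi$.

Each frame vertex is stationary and lies on two non-parallel edges, so $\xi$
vanishes there. The $4\times4$ matrix representing $\xi$ then has five
eigenvectors, any four of them independent. It is therefore scalar, and
$\xi=0$. This is the desired contradiction.
\end{proof}

\section{A Self-Locking Ribbon}\label{ribbon}

The two sides of the ribbon coincide in $P_0$. We must separate them without
adding any topology to the component, and we do so by winding one tightly
around the other. From now on the functions $\pi_i$ refer to the displaced
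vertices of a polygon in $\mathcal B$. Put
\[ h_i=\pi_i(w_i),\qquad p_i=-\pi_{i+1}(w_i),\qquad q_i=-\pi_{i-1}(w_i),
\qquad r_i=\pi_{i-2}(w_i). \]
For $1\le i\le m$, the numbers $h_i,p_i,q_i$ are linear coordinates for
$w_i-v_i$. Since the torsions are bounded below, these coordinates are
uniformly nondegenerate and uniformly Lipschitz in the $v_j$. By
\eqref{ends} and the positivity of the torsions, the quantities
\begin{equation}\label{big}
h_0,\quad p_0,\quad h_{m+1},\quad q_{m+1},\quad r_i\ \ (2\le i\le m+1),\quad
-\pi_{i+2}(w_i)\ \ (0\le i<m)
\end{equation}
are positive and bounded below throughout $\mathcal B$. The \emph{ribbon
inequalities} are
\begin{equation}\tag{R}
\begin{aligned}
h_i,\ p_i,\ q_i&>0 &&(1\le i\le m),\\
h_ih_{i+1}&<p_iq_{i+1} &&(0\le i\le m),\\
q_iq_{i+1}&<h_ir_{i+1} &&(1\le i\le m).
\end{aligned}
\end{equation}

To interpret them, let
\[ D_i=\{\pi_i=0,\ \pi_{i+1}\le0,\ \pi_{i-1}\ge0\}. \]
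This is the planar sector bounded by the rays from $v_i$ through $v_{i-1}$
and $v_{i+1}$. For $i=0$ we omit the last inequality and obtain a half-plane
bounded by the line of $e_0$. Under (R), the edge $e_i'$ crosses the plane
$\pi_i=0$ at the single point
\[ z_i=\frac{q_{i+1}w_i+h_iw_{i+1}}{q_{i+1}+h_i}. \]
The last two lines of (R) say precisely that $z_i$ is interior to $D_i$.

\begin{Lem}\label{lock}
If $P\in\mathcal B$ satisfies (R), then $e_i'$ is disjoint from each $e_j$
with $0\le i,j\le m$ and $|i-j|\le1$. An embedded limit of such polygons
again satisfies (R).
\end{Lem}

\begin{proof}
The edges $e_{i-1}$ and $e_i$ lie in $\partial D_i$, which $e_i'$ misses. For
$i<m$, the function $\pi_{i+2}$ vanishes on $e_{i+1}$ and is negative at both
ends of $e_i'$. This proves the first statement.

In an embedded limit the weak forms of (R) hold, and $e_i'$ contains a point
$z_i\in D_i$. We claim that $e_i'$ still misses $\partial D_i$. For $i\ge1$,
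it can meet the ray through $v_{i-1}$ only near $v_i$, and so only on
$e_{i-1}$. For $i<m$ we have $\pi_{i+2}\le0$ on $e'_i$, which excludes the
part of the line of $e_i$ beyond $v_{i+1}$. Finally, $e_0'$ can meet the line
of $e_0$ only near $v_1$, and $e_m'$ can meet the line of $e_m$ only near
$v_m$. In every case a point of $e_i'\cap\partial D_i$ would be a
self-intersection.

So $z_i$ is interior to $D_i$. The endpoint $w_i$ is not, because
$\pi_{i-1}(w_i)\le0$, or $h_0>0$ when $i=0$. Neither is $w_{i+1}$, because
$h_{i+1}\ge0$. If $e_i'$ lay in the plane of $D_i$, it would therefore cross
$\partial D_i$. Hence it crosses that plane transversally at an interior
point of $e_i'$, and $h_i,q_{i+1}>0$. The last two lines of (R) are then
strict, and they imply $p_i>0$.
\end{proof}

The next lemma explains why we needed $\mu$ to be much larger than $\rho^2$.

\begin{Lem}\label{contract}
Let $F_1,F_2,\dots$ be determinants of pairs of edges, each taken with a
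chosen sign. Let $Y$ consist of the polygons in $\mathcal B$ which satisfy
(R) and all the inequalities $F_j>0$. Suppose that every member of $Y$ has
$|u|\le\rho/2$. Suppose also that some $P^*\in\mathcal B$ has
$|u|\le\rho/2$, has $w_i=v_i$ for $1\le i\le m$, and has all
$F_j(P^*)\ge\mu$. If $N$ is large, then $Y$ is nonempty and contractible.
\end{Lem}

\begin{proof}
Describe a polygon by the numbers $h_i,p_i,q_i$, for $1\le i\le m$, and by
the list $z$ of all vertices other than $w_1,\dots,w_m$. Put
$\kappa=\rho\log N$. For $0<t\le1$ define $\Phi_t$ by
\begin{gather*}
z\mapsto z^*+t(z-z^*),\qquad h_i\mapsto t^{1+2\kappa}h_i,\qquad
p_i\mapsto tp_i,\\
q_i\mapsto tq_i\quad(i<m),\qquad q_m\mapsto t^{1+3\kappa}q_m .
\end{gather*}

Let $P\in Y$. In each of the last two lines of (R), consider the ratio of the
left side to the right. The explicit powers of $t$ multiply every such ratio
by at most $t^\kappa$. The quantities \eqref{big} change by factors at most
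$\exp O(\rho(1-t))\le t^{-O(\rho)}$. So all the ratios decrease, and (R) is
preserved.

Since $|t^{1+\theta}-t|\le\theta(1-t)$, each vertex of $\Phi_t(P)$ is within
$O(\kappa\rho(1-t))$ of the corresponding vertex of $tP+(1-t)P^*$. Thus
$\Phi_t(P)\in\mathcal B$. Each $F_j$ depends on only four vertices and has
bounded first and second derivatives, so
\[ F_j(\Phi_t(P))\ \ge\ tF_j(P)+(1-t)\bigl(\mu-O(\kappa\rho)\bigr)\ >\ 0 . \]
Therefore $\Phi_t(Y)\subset Y$.

Let $\widehat Y\supset Y$ be the convex set of coordinates in which the
vertices $z$ have displacement at most $\rho/2$, the frame is fixed, and the
$h_i,p_i,q_i$ are arbitrary positive numbers. As $t\to0$, the map $\Phi_t$
converges to $P^*$ and all the ratios tend to zero, uniformly on compact
subsets of $\widehat Y$. So every compact subset of $\widehat Y$ is
eventually carried into $Y$. A sphere in $Y$ bounds a disc in $\widehat Y$,
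and it follows that the sphere is null-homotopic in $Y$. As $Y$ is a nonempty
open subset of a Euclidean space, it is contractible.
\end{proof}

It remains to find the knot type. Let $P^*=P_0+\sigma u^\circ$, where
$u^\circ$ is the solution from Section~\ref{mech}, taken to be zero on the
ribbon and on $T$. Keeping $z=z^*$, choose vectors $d_i=w_i-v_i$ which
satisfy (R), as in the last proof. Replace them by $\varepsilon d_i$, with
$\varepsilon\to0$. The inequalities (R) hold for all small $\varepsilon$,
since each is either homogeneous in the $d_i$ or has a left side of higher
order.

Interpolate the $d_i$ linearly along the core. The resulting field is never
tangent to an edge, because $h_ih_{i+1}\ne p_iq_{i+1}$. At each vertex it is
transverse to the plane of the two edges, because $h_i\neq0$. Its small
multiples therefore sweep out an embedded band, whose sides are the ribbon
edges. The edges $e_0,e_0',e_m,e_m'$ leave the ends of this band transversally
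to it. For $e_0$ and $e_m$ this follows from $h_1,h_m\ne0$. For $e_0'$, the
pair $(\pi_1,\pi_2)$ has signs $(-,-)$ at $w_0$ and $(+,-)$ at $w_1$. For
$e_m'$ it follows from $q_mq_{m+1}\ne h_mr_{m+1}$.

So our polygon is a band sum of two polygons. One is $Q+\sigma u^\circ$ with
its corner at $o$ replaced by the three-edge path $v_0v_1w_1w_0$. This does
not change its type $K$. The other is the quadrilateral
$v_mv_{m+1}w_{m+1}w_m$, which is unknotted.

Apart from its endpoint, the core meets the flat disc bounded by $T$ only in
the needles belonging to $T$. Their gauge conditions have $\lambda>0$, so the
translated triangles of these needles miss $T$. We can thus push each such
needle back across its triangle into $B_{21}$, by a topological isotopy which
carries the band along. Afterwards, a thin convex neighborhood of the flat
disc meets the band only in a terminal strip. The arc of our knot in this
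neighborhood, closed up by the cross-section of the band on its boundary, is
isotopic to the quadrilateral. We may therefore replace the arc by that
cross-section, and then retract the whole band. This proves the following.

\begin{Lem}\label{type}
There are polygons arbitrarily close to $P_0+\sigma u^\circ$ which satisfy
(R), have the frame fixed, and have topological type $K$.
\end{Lem}

\section{The Geometric Knot Type}\label{assemble}

Fix $\eta$ as in Theorem~\ref{rigid}, small enough also for the last
argument of this section, and let $N$ be large. The only pairs of
non-adjacent edges of $P_0$ at distance at most $2\rho$ are:
\begin{enumerate}
\item the pairs $e_i',e_j$ with $|i-j|\le1$;
\item ribbon edges in contact;
\item either copy of a rail, together with the edge that it gauges;
\item the crossings of the mechanism;
\item an edge of a corner, together with its rocker.
\end{enumerate}
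No other non-adjacent edges can meet in $\mathcal B$, and adjacent edges are
never collinear there.

Let $\mathcal Z$ be the set of polygons in $\mathcal B$ which satisfy (R) and
the following sign conditions. For a pair of type (ii), $F$ has the same sign
as in $P_0$. For a pair of type (iii), it has the sign which by \eqref{lin}
means
\begin{equation}\label{rail}
\nu\cdot u_e(x)<\sigma\lambda+\nu\cdot u_{\rm rail}(x+\sigma\lambda\nu)
+O(\rho^2).
\end{equation}
For a pair of type (iv), it has the sign whose linearization is the crossing
condition. At each corner, at least one of the two determinants has the sign
whose linearization is the corresponding alternative.

By Theorem~\ref{rigid}, the ribbon edges of a polygon in $\mathcal Z$ have
normal displacement $o(\sigma)$. Then \eqref{rail} shows that $u/\sigma$
satisfies all the gauge conditions up to an error $o(1)$. These conditions
bound the normal displacement of every remaining edge. Each vertex lies on
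two edges whose angle is bounded away from $0$ and $\pi$, so
\begin{equation}\label{apriori}
|u|=O(\sigma)=o(\rho)\qquad\text{on }\mathcal Z .
\end{equation}

\begin{Lem}\label{clopen}
The set $\mathcal Z$ is open and closed in the space of embedded polygons
with the given frame vertices.
\end{Lem}

\begin{proof}
Pairs of type (i) are disjoint by Lemma~\ref{lock}, and pairs of types
(ii)--(iv) have $F\neq0$. At a corner, project along the displaced rocker.
The sign condition says that the image of the rocker lies outside the closed
sector spanned by the images of the two edges. So the members of
$\mathcal Z$ are embedded, and $\mathcal Z$ is open by \eqref{apriori}.

Consider an embedded limit of members of $\mathcal Z$. It satisfies (R) by
Lemma~\ref{lock}. No determinant of type (ii)--(iv) vanishes, by
Lemma~\ref{contact}; for type (ii) its hypothesis follows from (V). The image
of a rocker cannot lie on the boundary of a sector, for the rocker would then
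meet the corner. So the limit is in $\mathcal Z$.
\end{proof}

For a selector $\omega$, let $\mathcal Z_\omega$ be the open subset of
$\mathcal Z$ on which the alternative picked by $\omega$ holds at every
corner. These sets cover $\mathcal Z$. For a nonempty family $W$ of
selectors, put $\mathcal Z_W=\bigcap_{\omega\in W}\mathcal Z_\omega$.

If $P\in\mathcal Z_W$, then $u/\sigma$ solves $\mathcal L(W)$ up to an error
$o(1)$. By Lemma~\ref{model}, $\mathcal Z_W$ is therefore empty when
$\bigcap_{\omega\in W}S(\omega)$ is empty. Otherwise, let $u^*$ be our fixed
solution of $\mathcal L(W)$, and put $P^*=P_0+\sigma u^*$. At $P^*$, the
signed determinants of type (ii) are at least $\mu$ by (M). The other signed
determinants defining $\mathcal Z_W$ are at least a constant times $\sigma$,
by \eqref{lin}. Hence Lemma~\ref{contract} shows that $\mathcal Z_W$ is
nonempty and contractible.

The nerve theorem says that a space is homotopy equivalent to the nerve of a
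finite cover whose nonempty intersections are contractible. It holds for open
covers of paracompact spaces \cite[Corollary 4G.3]{AT} and for covers of
complexes by subcomplexes \cite[Theorem 10.6]{Bjorner}. The covers
$\{\mathcal Z_\omega\}$ and $\{S(\omega)\}$ have the same nerve, so
\[ \mathcal Z\simeq X . \]
In particular $\mathcal Z$ is connected. By Lemma~\ref{type}, all its members
have type $K$.

Finally we release the frame. Let $\mathcal E$ be the space of pairs $(g,P)$,
where $P\in\mathcal Z$, and $g$ is a $4\times4$ matrix of positive
determinant, taken up to positive multiples, such that $g(p,1)$ has positive
last coordinate for every vertex $p$ of $P$. Then $g$ acts projectively on
the convex hull of $P$, and $gP$ is an embedded polygon. Let
$\mathcal C\subset\Geo^{(n)}$ be the set of these polygons. The image of the
frame determines $g$, so $(g,P)\mapsto gP$ is injective. As $\mathcal E$ is a
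manifold of dimension $15+(3n-15)$, invariance of domain shows that
$\mathcal C$ is open and homeomorphic to $\mathcal E$.

In coordinates centered at a frame vertex, $g$ is uniquely the composite of
a map $x\mapsto x/(1+\phi\cdot x)$ and an orientation-preserving affine map.
For each $P$, the admissible vectors $\phi$ form a convex set containing $0$.
Therefore
\[ \mathcal C\simeq SO(3)\times\mathcal Z\simeq SO(3)\times X . \]
Thus $\mathcal C$ is connected and consists of polygons of type $K$. None of
them is planar, since the image of the frame is not.

We still have to check that $\mathcal C$ is closed in $\Geo^{(n)}$, that is,
that one cannot escape by a degenerating projective transformation. For small
$\eta$ and large $N$, every $P\in\mathcal B$ has the following property.
Given a plane $H\subset\R P^3$ and a point $a\in H$, there are two base rods
of $P$, neither contained in $H$, and a line through $a$ meeting the
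interiors of both. To see this, take two rods centered at a point of
$B_1\setminus H$, whose directions are independent together with the
direction to $a$. They cross transversally when seen from $a$. This is stable
under perturbation of the rods and of $(a,H)$, and the space of pairs $(a,H)$
is compact.

Suppose now that $g_jP_j\to P'\in\Geo^{(n)}$. Normalize the $g_j$ and pass to
a subsequence so that $g_j\to g\ne0$ and $P_j\to P\in\mathcal B$. For
corresponding vertices $p$ of $P$ and $p'$ of $P'$, we have
$g(p,1)=\lambda_p(p',1)$ with $\lambda_p\ge0$.

If $g$ is singular, choose a point $a$ in its projectivized kernel and a
plane $H$ containing that kernel. Take two base rods as above, and interior
points $x,y$ of them collinear with $a$. On each rod at least one endpoint
has $\lambda_p>0$. So $g(x,1)$ and $g(y,1)$ are nonzero, and they represent
points on the corresponding edges of $P'$. They are also proportional, since
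$a$ is in the kernel. Then two non-adjacent edges of $P'$ meet, which is
impossible.

So $g$ is nonsingular, and every $\lambda_p$ is positive. Then $P$ is
embedded, and it belongs to $\mathcal Z$ by Lemma~\ref{clopen}. Hence
$P'=gP\in\mathcal C$, and $\mathcal C$ is a path-component of $\Geo^{(n)}$.

The number $n$ is $2m$ plus a constant depending on $Q$. By
Lemma~\ref{thread}, as $N$ varies $m$ can take every sufficiently large
value. Starting instead with one more vertex in $Q$ gives the other parity of
$n$. This completes the proof of Theorem~\ref{main}.

The argument gives no useful estimate for $n$, so the least number of edges
of a geometrically knotted unknot remains unknown; by \cite{Calvo} it is at
least eight. Our contractions also change edge lengths, and we make no claim
about the components of the equilateral knot spaces.

\begin{thebibliography}{99}

\bibitem{Abel}
Z. Abel, E. D. Demaine, M. L. Demaine, S. Eisenstat, J. Lynch, and
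T. B. Schardl, \emph{Who needs crossings? Hardness of plane graph rigidity},
32nd International Symposium on Computational Geometry, 2016.

\bibitem{Biedl}
T. Biedl et al., \emph{Locked and unlocked polygonal chains in three
dimensions}, Discrete Comput. Geom. \textbf{26} (2001), 269--281.

\bibitem{Bjorner}
A. Bj\"orner, \emph{Topological methods}, Handbook of Combinatorics,
Elsevier, 1995, pp.~1819--1872.

\bibitem{BH}
T. Brendle and A. Hatcher, \emph{Configuration spaces of rings and wickets},
Comment. Math. Helv. \textbf{88} (2013), 131--162.

\bibitem{Budney}
R. Budney, \emph{Topology of spaces of knots in dimension 3},
arXiv:math/0506524.

\bibitem{Calvo}
J. A. Calvo, \emph{Geometric knot spaces and polygonal isotopy}, J. Knot
Theory Ramifications \textbf{10} (2001), 245--267; arXiv:math/9904037.

\bibitem{Hex}
J. A. Calvo, \emph{The embedding space of hexagonal knots}, Topology Appl.
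\textbf{112} (2001), 137--174.

\bibitem{CJ}
J. Cantarella and H. Johnston, \emph{Nontrivial embeddings of polygonal
intervals and unknots in 3-space}, J. Knot Theory Ramifications \textbf{7}
(1998), 1027--1039.

\bibitem{EL}
P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic
hypergraphs and some related questions}, Infinite and Finite Sets,
North-Holland, 1975, pp.~609--627.

\bibitem{FHW}
M. H. Freedman, Z.-X. He, and Z. Wang, \emph{M\"obius energy of knots and
unknots}, Ann. of Math. \textbf{139} (1994), 1--50.

\bibitem{Smale}
A. Hatcher, \emph{A proof of the Smale conjecture,
$\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. \textbf{117} (1983),
553--607.

\bibitem{AT}
A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem{KM}
M. Kapovich and J. J. Millson, \emph{Universality theorems for configuration
spaces of planar linkages}, Topology \textbf{41} (2002), 1051--1107.

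\bibitem{KR}
A. Kolpakov and I. Rivin, \emph{Discriminant varieties for stick knots and
links}, arXiv:2608.01277, 2026.

\bibitem{Mnev}
N. E. Mn\"ev, \emph{The universality theorems on the classification problem
of configuration varieties and convex polytopes varieties}, Lecture Notes in
Math., vol.~1346, Springer, 1988, pp.~527--543.

\bibitem{MR}
M. Molloy and B. Reed, \emph{Graph colouring and the probabilistic method},
Springer, 2002.

\bibitem{Randell}
R. Randell, \emph{A molecular conformation space}, MATH/CHEM/COMP 1987,
Elsevier, 1988, pp.~125--140.

\bibitem{Toussaint}
G. Toussaint, \emph{A new class of stuck unknots in $\mathrm{Pol}_6$},
Beitr\"age Algebra Geom. \textbf{42} (2001), 301--306.

\end{thebibliography}

\end{document}
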